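\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathsf C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title[Pipes and bounded cohomology]{On thin pipes and the bounded cohomology of volume-preserving diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
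Let $\D(M)$ be the identity component of the group of compactly supported volume-preserving diffeomorphisms of a $\nu$-dimensional manifold $M$ of finite volume. For $\nu\ge5$ we show that the transfer from the bounded cohomology of $\pi_1(M)$ to that of $\D(M)$ is injective in all degrees. For $\nu\ge3$ it detects every class that is non-zero in $H^*(M;\R)$. In particular, the volume class of Brandenbursky and Marcinkowski has positive norm for every closed oriented hyperbolic manifold. We also prove that for $\nu\ge4$ the group $\D(M)$ is never boundedly acyclic, even if $M$ is a ball. We let a discrete group rearrange the fluid discontinuously, realise the rearrangements smoothly by means of thin pipes, and show that bounded cohomology does not see the errors.
\end{abstract}
\maketitle

\section{Introduction}

Let an incompressible fluid fill a connected oriented manifold $M$ of dimension $\nu$. We assume that $M$ is closed or is the interior of a compact manifold, and that its volume form $\mu$ has total mass one. The configurations that the fluid can reach by a compactly supported motion form the group $\D(M)$, the identity component of the group of compactly supported $\mu$-preserving $C^\infty$ diffeomorphisms. We refer to \cite{AK} for its role in hydrodynamics.

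We study the bounded cohomology of $\D(M)$ as an abstract group. For a group $A$, this is the cohomology $H^*_b(A)$ of the complex
\[
C_b^k(A)=\ell^\infty(A^{k+1})^A
\]
of bounded real functions that are invariant under left translation. The supremum norm induces a seminorm on it. The group $A$ is \emph{boundedly acyclic} if $H_b^k(A)=0$ for all $k\ge1$. For a topological group, continuous cochains give the spaces $H^*_{cb}$.

Bounded classes on $\D(M)$ arise by recording how a particle travels and how it is deformed, and then averaging over all particles. Put
\[
\pi=\pi_1(M),\qquad L=\pi\times\SL_\nu(\R).
\]
Let $\widetilde\D(M)$ be the group of those lifts of elements of $\D(M)$ to the universal cover $\widetilde M$ that come from compactly supported isotopies. It is a central extension of $\D(M)$. The two groups therefore have isometrically isomorphic bounded cohomology \cite{Gromov}, and we identify these spaces.

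Let $P$ be the space of frames $\xi\colon\R^\nu\to T\widetilde M$ of volume one. The group $L$ acts on $P$ by $(\gamma,\mathsf A)\xi=d\gamma\circ\xi\circ\mathsf A^{-1}$. This action is free, has quotient $M$, and commutes with that of $\widetilde\D(M)$. A \emph{gauge} is an equivariant Borel map $\chi\colon P\to L$. For a continuous bounded cochain $c$ on $L$ set
\begin{equation}\label{eq:transfer}
\T_\chi c\,(g_0,\dots,g_k)=\int_M c\big(\chi(g_0^{-1}\xi),\dots,\chi(g_k^{-1}\xi)\big)\,d\mu(x),
\end{equation}
where $\xi$ is any frame above $x$. This is a chain map. If $c$ is a $k$-cocycle and $\chi'$ is a second gauge, the prism formula gives
\begin{equation}\label{eq:gauge}
\T_{\chi'}c-\T_\chi c=\delta b\qquad\text{with }\|b\|\le k\|c\|.
\end{equation}
We thus obtain the \emph{transfer} $\T\colon H^*_{cb}(L)\to H_b^*(\D(M))$, of norm at most one.

The space $H^*_{cb}(L)$ contains $H_b^*(\pi)$ and $H^*_{cb}(\SL_\nu(\R))$ as direct summands. On the first one, $\T$ is the map of Brandenbursky and Marcinkowski \cite{BM1}, which extends to all degrees the quasimorphisms of Gambaudo--Ghys \cite{GG} and Polterovich \cite{Polterovich}. On the second one it generalises the Ruelle invariant; compare \cite{BG,Reznikov}. The difficulty is to show that transferred classes are not zero. The following is known.

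\begin{thm}[Brandenbursky--Marcinkowski \cite{BM1,BM2}]\label{thm:BM}
If $\pi$ surjects onto a non-abelian free group, then $\T(H^k_b(\pi))$ is infinite-dimensional for $k=2,3$. If $M$ is a hyperbolic surface, or belongs to a certain class of hyperbolic $3$-manifolds, then the transfer of the hyperbolic volume class has positive norm.
\end{thm}

Nitsche \cite{Nitsche} reached higher even degrees for special manifolds. Further results for surfaces are in \cite{Kimura,Brandenbursky}. To our knowledge it has remained open whether the volume class survives in general, and whether the transfer has a kernel at all.

The question is also of interest when $\pi$ is trivial. The group of compactly supported diffeomorphisms of $\R^\nu$ is boundedly acyclic \cite{MN}, and so is its volume-preserving subgroup when the volume is infinite \cite{CFLM}. The authors of \cite{CFLM} point out that they know of no result on the bounded cohomology for a ball of finite volume and dimension $\nu\ge3$.

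Our first result shows that the transfer loses nothing in high dimensions.

\begin{thm}\label{thm:main}
Let $\nu\ge5$ and $k\ge1$. Then $\T\colon H^k_{cb}(\pi\times\SL_\nu(\R))\to H^k_b(\D(M))$ is injective, and there is $C=C(M,k)$ such that
\begin{equation}\label{eq:main}
\|\T\alpha\|\le\|\alpha\|\le C\,\|\T\alpha\|\qquad\text{for all }\alpha .
\end{equation}
For $\nu=4$ the same holds on the summand $H^k_{cb}(\SL_4(\R))$.
\end{thm}

The second result includes dimensions three and four. We pair $H_b^k(\pi)$ with $H_k(M;\R)$ by means of the classifying map $M\to B\pi$.

\begin{thm}\label{thm:low}
Let $\nu\ge3$, $k\ge1$ and $z\in H_k(M;\R)$. There is $C_z>0$ such that
\[
|\langle\alpha,z\rangle|\le C_z\,\|\T\alpha\|\qquad\text{for all }\alpha\in H^k_b(\pi).
\]
\end{thm}

\begin{coro}\label{coro:main}\leavevmode
\begin{enumerate}
\item For every closed oriented hyperbolic manifold $M$, the transfer of the volume class has positive norm in $H^\nu_b(\D(M))$.
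\item If $\nu\ge4$ and $d=\frac12\nu(\nu+1)-1$, then $H^d_b(\D(M))\neq0$ for every $M$. In particular, the group of a ball of finite volume is not boundedly acyclic.
\end{enumerate}
\end{coro}

In \cite{BM1,BM2} the classes coming from $\pi$ are defined on the larger group of measure-preserving homeomorphisms isotopic to the identity. They restrict to ours, so the lower bounds hold for that group as well.

\subsection*{Outline}
Section \ref{sec:ideas} explains the method and lists the cases that remain open. Section \ref{sec:algebra} contains the algebraic tools. In Section \ref{sec:setup} we introduce the discrete rearrangements and approximate them by diffeomorphisms. Section \ref{sec:pipes} shows that the errors form a boundedly acyclic group if $\nu\ge4$. Section \ref{sec:shell} gives a substitute that works for $\nu\ge3$. The results above are deduced in Section \ref{sec:back}.

\section{Main ideas \& relation to earlier approaches}\label{sec:ideas}

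\subsection{A discrete model}
Fix a small cube $Q\subset M$. If discontinuous maps are allowed, then $\pi\times\SL_\nu(\Z)$ acts on the fluid. An element of $\pi$ carries the content of $Q$ around a loop. A matrix acts on $Q$ as on a torus, that is, it deforms $Q$ linearly, cuts the result into cells and puts the cells back. For this action, \eqref{eq:transfer} returns $\mu(Q)\,c$ up to a constant. The model therefore detects every class, and the task is to pass from it to $\D(M)$.

\subsection{Thin pipes}
We take the picture of thin pipes from the proof of the sharp Shnirelman inequality by Schiffer and Zizza \cite{SZ}. They turn a permutation of cubes into an incompressible flow by sending each cube through its own pipe. Two features make this possible: for $\nu\ge3$ pipes can be laid so that they miss each other, and a pipe carries any prescribed volume, however thin it is. Similar features, obtained here from general position and Moser's theorem, appear in three places.
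\begin{enumerate}
\item Moving cells through pipes realises each discrete rearrangement up to an error of arbitrarily small volume.
\item The errors live in thin walls around the cells. A wall cannot be moved off itself, because it encloses a large volume. This changes once every cell is joined to the outside by a pipe. Any finite family of pipe systems is avoided by a further one, so the choice of pipes does not affect bounded cohomology.
\item A spherical wall can be shifted radially if the displaced fluid is returned through a pipe that crosses it. This gives the result in dimension three.
\end{enumerate}

\subsection{Comparison with previous methods}
In \cite{BM1,BM2,Kimura,Nitsche} a class is detected on a group that really acts on $M$, such as a free group or a product of free groups. The class must then be non-zero already on that group. Here the relations of the model hold only up to small errors, and no action is needed.

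The treatment of the errors relies on several known tools. Displacement of supports goes back to work such as \cite{BIP}, and we use it through Monod's theorem on lamplighter groups \cite{Monod2}, in the spirit of \cite{CFLM}. Complexes defined by a generic relation, with germs as vertices, are due to Monod and Nariman \cite{MN}. Zhou \cite{Zhou} used complexes of arcs to prove that the full diffeomorphism group of $S^\nu$, $\nu\ge4$, is boundedly acyclic, and Section \ref{sec:pipes} follows a similar scheme. What we add is the control of volume, uniformly in the number of cells, together with the averaging argument of Section \ref{sec:shell} and the passage to the discrete model.

\subsection{Limits in low dimensions}
In dimension three, disjoint pipes can be knotted and linked. In dimension four, the discs that realise the relations of $\pi$ may intersect. For these reasons we do not answer the following questions.

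\medskip\noindent\textbf{Open Problem 1.} Is $\T$ injective on all of $H_b^*(\pi)$ for $\nu=3,4$?

\smallskip\noindent\textbf{Open Problem 2.} Is $\D(M)$ boundedly acyclic if $M$ is a three-dimensional ball?

\subsection*{Notation}
\begin{itemize}
\item $\Diff_c(Z)_0$ is the group of endpoints of compactly supported isotopies of $Z$.
\item $\D(Z)$ is its subgroup of volume-preserving elements. The volume of $Z$ may be infinite. By Moser's theorem this agrees with the definition of $\D(M)$.
\item A map is \emph{trivial near} a set if it is the identity on a neighbourhood of it.
\item Closed balls are smoothly embedded, and $\natural$ is the boundary connected sum.
\item An \emph{ultralimit} over a directed set is taken along a fixed ultrafilter containing all final segments.
\end{itemize}

\section{The algebraic tools}\label{sec:algebra}

The material of this section is essentially known; see \cite{MN,FLM,CFLM}. We include the arguments because we need uniform constants.

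\begin{definition}
Let $\C=(\C_k)_{k\ge1}$ be a sequence of positive numbers. A group is \emph{$\C$-acyclic} if each bounded $k$-cocycle $c$, $k\ge1$, has a primitive of norm at most $\C_k\|c\|$.
\end{definition}

By the open mapping theorem, every boundedly acyclic group is $\C$-acyclic for some $\C$. We write $\C'$ for any sequence that depends only on $\C$. Recall that for $A_0\le A$ an $A_0$-equivariant retraction $A\to A_0$ gives a homotopy equivalence
\begin{equation}\label{eq:sub}
\ell^\infty(A^{\bullet+1})^{A_0}\simeq C_b^\bullet(A_0),
\end{equation}
in which all norms are bounded in terms of the degree.

\begin{lemma}\label{lem:stable}\leavevmode
\begin{enumerate}
\item If every finite subset of $A$ lies in a $\C$-acyclic subgroup, then $A$ is $\C$-acyclic.
\item If a $\C$-acyclic subgroup $A_0\le A$ contains $[A,A]$, then $A$ is $\C'$-acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
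For (i), choose a primitive on such a subgroup for each finite subset and take the pointwise ultralimit. For (ii), use \eqref{eq:sub} to find an $A_0$-invariant primitive on $A$. Then average it with an invariant mean of the abelian group $A/A_0$.
\end{proof}

We use Monod's theorem \cite{Monod2} that $A\wr\Z=(\bigoplus_\Z A)\rtimes\Z$ is boundedly acyclic for every group $A$.

\begin{lemma}[Displacement]\label{lem:disp}
Let $A\le B$. Suppose that for each finite $H\subset A$ and each $m\in\N$ there is $u\in B$ such that $H$ commutes elementwise with $u^lHu^{-l}$ for $1\le l\le m$. Then the restriction $H_b^k(B)\to H_b^k(A)$ is zero for $k\ge1$.

Moreover, there is a universal $\C^*$ such that all groups which satisfy the hypothesis with $B=A$ are $\C^*$-acyclic.
\end{lemma}
\begin{proof}
Form the ultrapower $B^*$ of $B$ over the directed set of pairs $(H,m)$. The given elements define $u\in B^*$ such that the subgroups $u^lAu^{-l}$, $l\in\Z$, commute pairwise. Hence $A\to B^*$ extends to a homomorphism $A\wr\Z\to B^*$. A bounded cocycle on $B$ extends to $B^*$ by ultralimit. The restriction therefore factors through $H_b^k(A\wr\Z)=0$.

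The hypothesis with $B=A$ passes to direct sums, and a retract of a $\C$-acyclic group is $\C$-acyclic. If there were no common constant in some degree, the direct sum of a sequence of worse and worse examples would give a contradiction.
\end{proof}

Let $X$ be a set with a symmetric relation, which we call \emph{compatibility}. Let $X_p$ be the set of tuples $(x_0,\dots,x_p)$ such that $x_i$ and $x_j$ are compatible for $i\ne j$. We call $X$ \emph{generic} if for each finite subset there is an element compatible with all of its members. If a group $A$ acts on $X$ and preserves the relation, we form the double complex
\begin{equation}\label{eq:double}
\mathcal C^{p,q}=\ell^\infty(X_p\times A^{q+1})^A .
\end{equation}
Its \emph{columns} are the complexes with $p$ fixed.

\begin{lemma}\label{lem:double}\leavevmode
\begin{enumerate}
\item If $X$ is generic, the inclusion of $C_b^\bullet(A)$ into the total complex of \eqref{eq:double} is an isomorphism in cohomology.
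\item Suppose in addition that the stabilisers of all simplices are $\C$-acyclic, and that $X_\bullet/A=Y_\bullet$ for a generic $Y$. Then $A$ is $\C'$-acyclic.
\item If $\rho\colon A\to\Lambda$ is onto and has boundedly acyclic kernel, then $\rho^*\colon H_b^k(\Lambda)\to H^k_b(A)$ is bijective and has a bounded inverse.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For each finite $F\subset X$ choose $y_F$ compatible with $F$. The formula
\[
hf(x_0,\dots,x_{p-1})=\lim_F f(y_F,x_0,\dots,x_{p-1})
\]
is a contraction of norm one of the augmented complex $\ell^\infty(X_\bullet)$. Since $A$ acts freely on $A^{q+1}$, it contracts each row of \eqref{eq:double}, augmented by $C^q_b(A)$.

(ii) Column $p$ is the bounded product, over the orbits of simplices $\sigma$, of the complexes $\ell^\infty(A^{\bullet+1})^{A_\sigma}$. By \eqref{eq:sub} it is exact in positive degrees, with controlled primitives. Its cohomology in degree zero is $\ell^\infty(Y_p)$. Taking primitives $k$ times, we replace a cocycle $c\in C^k_b(A)$ by a cohomologous cocycle in $\ell^\infty(Y_k)$. The latter has a controlled primitive, as $Y$ is generic. The contraction of the rows turns the resulting primitive in the total complex into one in $C_b^{k-1}(A)$. Every step has a bound that depends only on $\C$ and $k$.

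(iii) Bijectivity is proved in \cite{MN}; it follows from the same double complex with $X=\Lambda$ and all pairs compatible. The map $(c,b)\mapsto\rho^*c+\delta b$, defined on cocycles $c$ and cochains $b$, is thus onto the Banach space of bounded cocycles of $A$. The open mapping theorem gives the bound.
\end{proof}

\section{Discrete configurations \& setup}\label{sec:setup}

Throughout, $\nu\ge3$. We use Moser's theorem \cite{Moser} in the following form. If two volume forms on a connected manifold $Z$ agree outside a compact set and their difference has integral zero, then an element of $\Diff_c(Z)_0$ carries one to the other.

\subsection{Four geometric lemmas}

\begin{lemma}[Correcting the volume]\label{lem:moser}
Let $F\subset Z$ be closed, with $Z\setminus F$ connected. If $f\in\Diff_c(Z)_0$ preserves the volume form $\omega$ near $F$, then $fm\in\D(Z)$ for some $m\in\Diff_c(Z\setminus F)_0$.
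\end{lemma}
\begin{proof}
The form $f^*\omega-\omega$ has compact support in $Z\setminus F$ and integral zero. Apply Moser's theorem in $Z\setminus F$.
\end{proof}

\begin{lemma}[Transport through pipes]\label{lem:transport}
Let $K_1,\dots,K_h$ be disjoint closed balls in a connected manifold $Z$, with centres $x_j$. Let $e_j$ be embeddings of neighbourhoods of the $K_j$ that preserve the volume form, with the $e_j(K_j)$ disjoint. Let $\gamma_j$ be a path from $x_j$ to $e_j(x_j)$. Then some $g\in\D(Z)$ equals $e_j$ near $K_j$ for all $j$, and is the endpoint of an isotopy under which each $x_j$ traces a path homotopic to $\gamma_j$.
\end{lemma}
\begin{proof}
Perturb the paths so that the moving points never collide. Shrink slightly larger balls towards the centres and move them along thin tubes around the paths. As the $e_j$ preserve orientation, the balls can be turned and expanded so as to arrive at the embeddings $e_j$. Extend this motion to an ambient isotopy and apply Lemma \ref{lem:moser} with $F=\bigcup K_j$.
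\end{proof}

\begin{lemma}[Twists commute]\label{lem:twist}
Let $K\subset Z$ be a finite union of disjoint closed balls. Suppose that $f,g\in\Diff_c(Z)_0$ are trivial near $K$ and are endpoints of isotopies under which all centres trace null-homotopic loops. Then $[f,g]\in\Diff_c(Z\setminus K)_0$.
\end{lemma}
\begin{proof}
Enlarge the $h$ balls slightly to a set $K^+$ that is still fixed by $f$ and $g$. Restriction to $K^+$ is a fibration from the compactly supported diffeomorphisms to the space of embeddings of $K^+$ \cite{Palais}. The base is weakly equivalent to the space of configurations of $h$ framed points. For $\nu\ge3$, ordered configurations of $h$ points have fundamental group $\pi_1(Z)^h$. The loops of embeddings given by the two isotopies therefore lie in the image of the abelian group $\pi_1(\mathrm{SO}(\nu))^h$. Hence $f$ and $g$ commute in $\pi_0$ of the fibre.
\end{proof}

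A \emph{slab} is a manifold diffeomorphic to $N\times\R$, where $N$ is the interior of a compact connected manifold with non-empty boundary. A \emph{box} in it is a set that corresponds under some such diffeomorphism to $N_0\times[0,1]$, where $N_0$ is the complement of an open collar of the boundary. Every compact subset of a slab lies in a box.

\begin{lemma}[Displacing a box]\label{lem:box}
Let $R$ be a box in a slab $Y$ with volume form $\omega$. If $\omega(Y)>(m+1)\,\omega(R)$, there is $u\in\D(Y)$ such that $R,uR,\dots,u^mR$ are disjoint.
\end{lemma}
\begin{proof}
Let $s\in\Diff_c(Y)_0$ be the translation by $2$ near $N_0\times[0,2m+1]$, and put $R_l=s^lR$ for $0\le l\le m$. Any union of these sets has connected complement. By the volume assumption there is a volume form $\omega'$ that equals $(s^l)_*\omega$ near $R_l$, equals $\omega$ outside a compact set, and satisfies $\int(\omega'-\omega)=0$. Moser's theorem gives $\phi\in\Diff_c(Y\setminus R)_0$ with $\phi_*\omega'=\omega$. By Lemma \ref{lem:moser}, some $\omega'$-preserving $s'\in\Diff_c(Y)_0$ equals $s$ near $R_0\cup\dots\cup R_{m-1}$. Take $u=\phi s'\phi^{-1}$.
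\end{proof}

\subsection{The working region}

\begin{lemma}\label{lem:region}
If $\nu\ge5$, there is a compact connected manifold $\overline N$ with non-empty boundary and an embedding of $\overline U=\overline N\times[-1,1]$ into $M$, of codimension zero, that induces an isomorphism of fundamental groups.
\end{lemma}
\begin{proof}
Fix a finite presentation of $\pi$. Attach $1$-handles to a $(\nu-1)$-disc along arcs that represent the generators. This gives a two-sided hypersurface $N_1$, which we thicken to $U_1=N_1\times[-1,1]$. Since $\dim\partial N_1\ge3$, the relators are represented by disjoint embedded circles in $\partial N_1$. The set $U_1$ is a regular neighbourhood of a graph and $\nu\ge5$. By general position, the circles bound disjoint embedded discs in the complement of the interior of $U_1$.

The normal field of $N_1$ along each circle extends to a unit normal field of its disc, because $\pi_1(S^{\nu-3})=0$. Thicken each disc in the normal directions orthogonal to this field. This attaches $2$-handles to $N_1$ and yields a two-sided hypersurface $\overline N$ with the given presentation of its fundamental group.
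\end{proof}

For $\nu\ge5$ we fix this $\overline U$ and put $\pi'=\pi$. For $\nu=4$ we take $\overline N$ to be a disc and put $\pi'=\{1\}$. In both cases the interior $U$ satisfies $\pi_1(U)=\pi'\le\pi$. We regard $\D(U)$ as a subgroup of $\widetilde\D(M)$ by lifting isotopies supported in $U$.

\subsection{The discrete action and its approximation}
Let $Q\subset U$ be the image of a cube $(0,\ell)^\nu$ under a chart that preserves the volume form. Fix a lift $\widetilde Q$, and write $\tilde x\in\widetilde Q$ for the lift of $x\in Q$. Put
\[
\Lambda=\pi'\times\SL_\nu(\Z).
\]
For $\lambda=(\gamma,\mathsf A)\in\Lambda$ define a map $\psi_\lambda$ of $\widetilde M$ by
\begin{equation}\label{eq:psi}
\psi_\lambda(\beta\tilde x)=\beta\gamma^{-1}\tilde y,\qquad y=\mathsf Ax \bmod \ell\Z^\nu,\qquad x\in Q,\ \beta\in\pi,
\end{equation}
and let it be the identity outside the preimage of $Q$. Up to null sets, this is a measure-preserving action of $\Lambda$ that commutes with $\pi$. Each $\psi_\lambda$ is smooth above an open set of full measure.

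\begin{definition}
A sequence $(g_i)$ in $\D(U)$ \emph{approximates} $\lambda$ if there are open sets $\Omega_i\subset U$ with $\mu(U\setminus\Omega_i)\to0$ such that $g_i=\psi_\lambda$ above $\Omega_i$. Let $\E$ be the group of sequences that approximate some $\lambda\in\Lambda$, where sequences that agree for large $i$ are identified. Let $\rho\colon\E\to\Lambda$ be the resulting homomorphism, and let $\K=\ker\rho$ be the \emph{group of errors}.
\end{definition}

The map $\rho$ is well defined because distinct $\psi_\lambda$ differ almost everywhere above $Q$.

\begin{lemma}\label{lem:onto}
The homomorphism $\rho$ is onto.
\end{lemma}
\begin{proof}
By Vitali's theorem, all of $U$ except a set of measure $1/i$ is covered by finitely many disjoint closed balls above which $\psi_\lambda$ is smooth. Apply Lemma \ref{lem:transport} in $U$, with the embeddings and the homotopy classes of paths prescribed by \eqref{eq:psi}.
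\end{proof}

\section{Construction of pipe systems}\label{sec:pipes}

The aim of this section is the following statement.

\begin{thm}\label{thm:errors}
If $\nu\ge4$, the group $\K$ is boundedly acyclic.
\end{thm}

Fix a finite subset of $\K$. By Lemma \ref{lem:stable}(i), it suffices to place it in a subgroup that is acyclic with universal constants.\subsection{Cells and walls}
For each $i$ choose a non-empty finite family of disjoint closed balls $K_{ij}\subset U$ above which the $i$-th terms of all the given sequences are trivial. By Vitali's theorem we can arrange that
\[
\varepsilon_i=\mu\Big(U\setminus\bigcup_jK_{ij}\Big)\longrightarrow0 .
\]
There is no bound on the number of balls. For $0\le t<1$ let $K_{ij}(t)$ be the concentric ball of volume $(1-t)\mu(K_{ij})$. Define the \emph{wall}
\begin{equation}\label{eq:wall}
Z_i(t)=U\setminus\bigcup_jK_{ij}(t),\qquad \mu(Z_i(t))=\varepsilon_i+t\,(\mu(U)-\varepsilon_i).
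\end{equation}
We consider two subgroups of $\K$:
\begin{itemize}
\item $A$ consists of the sequences with $g_i\in\D(Z_i(t_i))$ for some sequence $t_i\to0$;
\item $A'$ consists of the sequences in $\D(U)$ whose lifts are trivial near the preimage of $\bigcup_jK_{ij}(t_i)$ for some sequence $t_i\to0$.
\end{itemize}
Then $A\le A'$, and $A'$ contains the given finite set. For an element of $A'$, the centres of the balls trace loops that are null-homotopic in $M$, and hence in $U$. Lemma \ref{lem:twist} gives $[A',A']\le A$. By Lemma \ref{lem:stable}(ii), it remains to show that $A$ is acyclic with universal constants.

\subsection{Standard pipes}
The boundary of $\overline U$ is connected. By the disc theorem, removing the open balls from $\overline U$ leaves a manifold diffeomorphic to
\begin{equation}\label{eq:model}
\overline U\,\natural\,(S^{\nu-1}\times[0,1])\,\natural\cdots\natural\,(S^{\nu-1}\times[0,1]).
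\end{equation}
There is one shell for each ball. The sums are taken along $S^{\nu-1}\times\{0\}$, and $S^{\nu-1}\times\{1\}$ corresponds to $\partial K_{ij}$. Fix an open disc $\Theta\subset S^{\nu-1}$, and take the sums away from its closure.

For $\theta\in\Theta$ let $\Gamma_{i,\theta}$ be the union of the arcs $\{\theta\}\times(0,1]$ in all the shells, each continued radially into its ball. This \emph{pipe system} joins every cell to the boundary of $U$. It meets each $Z_i(t)$ in a closed one-dimensional submanifold, and systems with different $\theta$ are disjoint.

\begin{lemma}\label{lem:slab}
For distinct $\theta_0,\dots,\theta_p\in\Theta$, the manifold $Z_i(t)\setminus\bigcup_l\Gamma_{i,\theta_l}$ is a slab.
\end{lemma}
\begin{proof}
Let $\Sigma$ be $S^{\nu-1}$ with $p+1$ open discs removed. By \eqref{eq:model}, the manifold is the interior of the boundary connected sum of $\overline N\times[0,1]$ and copies of $\Sigma\times[0,1]$. All these summands have connected boundary. Their sum is therefore $(\overline N\,\natural\,\Sigma\,\natural\cdots\natural\,\Sigma)\times[0,1]$.
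\end{proof}

\subsection{The complex of pipe systems}
Let $A_\theta\le A$ consist of the sequences for which $g_i$ is trivial near $\Gamma_{i,\theta}$ for large $i$. Put
\[
X=\{(\theta,aA_\theta):\theta\in\Theta,\ a\in A\}.
\]
For large $i$, such a vertex determines the pipe system $a_i\Gamma_{i,\theta}$. Two vertices are compatible if their systems are disjoint for all large $i$. This forces their labels $\theta$ to differ, since $a_i$ has compact support. The group $A$ acts on $X$ by left multiplication.

The set $X$ is generic. Indeed, a one-dimensional submanifold meets $\Gamma_{i,\theta}$ only for a null set of $\theta$, because $\dim\Theta\ge2$. A countable union of null sets is null. Given finitely many vertices, the vertex $(\theta,A_\theta)$ is thus compatible with all of them for almost every $\theta$.

\begin{lemma}[Straightening]\label{lem:straight}
Each simplex $\big((\theta_l,a^lA_{\theta_l})\big)_{l=0}^p$ lies in the orbit of $\big((\theta_l,A_{\theta_l})\big)_{l=0}^p$.
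\end{lemma}
\begin{proof}
By induction we may assume that the vertices with index smaller than $l$ are already standard. Fix a large $i$ and work in a wall $Z=Z_i(t_i)$ with $a=a^l_i\in\D(Z)$. Let $\Gamma=\Gamma_{i,\theta_l}$, and let $\Gamma'$ be the union of the earlier standard systems. Then $\Gamma'$ misses both $\Gamma$ and $a\Gamma$.

Choose a compactly supported isotopy $a_\tau$ of $Z$ from the identity to $a$. The trace $\bigcup_\tau a_\tau\Gamma$ is at most two-dimensional, and $2+1<\nu$. By general position there is a small compactly supported diffeomorphism $\phi$, trivial near $\Gamma\cup a\Gamma$, such that $\phi^{-1}\Gamma'$ misses the trace. The isotopy $\phi a_\tau\phi^{-1}$ then moves $\Gamma$ in the complement of $\Gamma'$, and its endpoint equals $a$ near $\Gamma$.

Cut off its vector field near $\Gamma'$, leaving it unchanged near the trace of $\Gamma$. We obtain an element of $\Diff_c(Z)_0$ that equals $a$ near $\Gamma$ and is trivial near $\Gamma'$. By Lemma \ref{lem:moser} with $F=\Gamma\cup\Gamma'$, there is $b_i\in\D(Z)$ with the same two properties. The inverse of $(b_i)\in A$ fixes the earlier vertices and makes the $l$-th one standard.
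\end{proof}

It follows that $X_\bullet/A=Y_\bullet$, where $Y=\Theta$ and compatible means distinct. This set is generic.

\subsection{The stabilisers}
By Lemma \ref{lem:straight}, every stabiliser is conjugate to a group $S=A_{\theta_0}\cap\dots\cap A_{\theta_p}$. We check the hypothesis of Lemma \ref{lem:disp} for $S$.

Let $H\subset S$ be finite and let $m\in\N$. Write $Y_i(t)=Z_i(t)\setminus\bigcup_l\Gamma_{i,\theta_l}$. There is a sequence $t_i\to0$ such that the $i$-th terms of $H$ have compact support in $Y_i(t_i)$. By Lemma \ref{lem:slab}, these supports lie in a box $R_i\subset Y_i(t_i)$. Put
\[
t_i'=(\varepsilon_i+t_i)^{1/2}\longrightarrow0 .
\]
Radial stretching gives a diffeomorphism $Y_i(t_i)\to Y_i(t'_i)$ that is trivial near $R_i$. Hence $R_i$ is also a box in $Y_i(t_i')$. By \eqref{eq:wall},
\[
\frac{\mu(Y_i(t'_i))}{\mu(R_i)}\ \ge\ \frac{t_i'\,(\mu(U)-\varepsilon_i)}{\varepsilon_i+t_i}\longrightarrow\infty .
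\]
For large $i$, Lemma \ref{lem:box} gives $u_i\in\D(Y_i(t_i'))$ such that $R_i,u_iR_i,\dots,u_i^mR_i$ are disjoint. The sequence $u=(u_i)$ lies in $S$ and has the required property.

\begin{proof}[Proof of Theorem \ref{thm:errors}]
All stabilisers are $\C^*$-acyclic by Lemma \ref{lem:disp}. Both $X$ and the quotient are generic. By Lemma \ref{lem:double}(ii), the group $A$ is acyclic with universal constants, which is what remained to be shown.
\end{proof}

\section{A construction for low dimensions}\label{sec:shell}

For $\nu=3$ the proof of Lemma \ref{lem:straight} breaks down. We now treat the wall around a single cell by an argument that needs no information on how the pipes are knotted. Let
\[
W=S^{\nu-1}\times(0,\infty),\qquad \widehat W=S^{\nu-1}\times\R,
\]
with the product volume form and coordinates $(\theta,r)$.

\begin{thm}\label{thm:shell}
If $\nu\ge3$, the group $\D(W)$ is boundedly acyclic.
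\end{thm}

In this section $A=\D(W)$ and $\widehat A=\D(\widehat W)$. Let $s_\tau$ be the shift $r\mapsto r+\tau$, and put $T(a)=s_1as_{-1}$. Then $T$ is an automorphism of $\widehat A$ that maps $A$ into itself. We show that an average of its powers acts on $H_b^*(A)$ both invertibly and trivially.

\subsection{Returning the flux through a pipe}
For $\theta\in S^{\nu-1}$ let $\Gamma_\theta=\{\theta\}\times(0,\infty)$, and let $A_\theta$ be the subgroup of elements that are trivial near $\Gamma_\theta$. As before, $X$ is the set of pairs $(\theta,aA_\theta)$, and two pairs are compatible if their arcs $a\Gamma_\theta$ are disjoint. It is generic because $\nu-1\ge2$. The rule $T(\theta,aA_\theta)=(\theta,T(a)A_\theta)$ preserves compatibility. Hence $T$ acts on the double complex \eqref{eq:double}.

\begin{lemma}\label{lem:inner}
Let $n\in\N$ and $\sigma\in X_p$, and let $H$ be a finite subset of the stabiliser of $\sigma$. There is $b\in A$ with $b\sigma=T^n\sigma$ and $bhb^{-1}=T^n(h)$ for all $h\in H$.
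\end{lemma}
\begin{proof}
Write $\sigma=\big((\theta_l,a_lA_{\theta_l})\big)_l$ and $\Gamma=\bigcup_la_l\Gamma_{\theta_l}$. The elements of $H$ are trivial near $\Gamma$. Choose $0<r_0<r_1$ such that the supports of $H$ and of all $a_l$ lie in $\{r_0<r<r_1\}$. Choose open discs $D_l\ni\theta_l$ so small that the tubes $a_l(D_l\times\R)$ have disjoint closures and miss the supports of $H$. These supports then lie in the compact set
\[
F=\{r_0\le r\le r_1\}\setminus\bigcup_la_l(D_l\times\R).
\]
It suffices to find $b\in A$ with
\begin{equation}\label{eq:b}
b=s_n\ \text{ near }F,\qquad b=T^n(a_l)\,a_l^{-1}\ \text{ near }a_l\Gamma_{\theta_l}.
\end{equation}

Let $\varphi_l\in C_c^\infty(D_l)$ equal one near $\theta_l$. Consider the isotopy of $\widehat W$ given by
\[
b_\tau=s_\tau\circ\prod_l a_l\exp(-\tau\varphi_l\partial_r)\,a_l^{-1},\qquad 0\le\tau\le n .
\]
Near $F$ it equals $s_\tau$. Near $a_l\Gamma_{\theta_l}$ it equals $s_\tau a_ls_{-\tau}a_l^{-1}$, which is supported in $\{r_0\le r\le r_1+n\}$. Multiply its vector field by a function of $r$ that equals one near $[r_0,r_1+n]$ and has compact support in $(0,\infty)$. This does not change the motion near $F\cup\Gamma$.

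We obtain an element of $\Diff_c(W)_0$ that satisfies \eqref{eq:b}, and so preserves volume near $F\cup\Gamma$. The complement of $F\cup\Gamma$ in $W$ is connected, since the punctured tubes join its two ends. Lemma \ref{lem:moser} gives $b$. It is through these tubes that the displaced volume is returned.
\end{proof}

\subsection{Averaging}
\begin{proof}[Proof of Theorem \ref{thm:shell}]
Let $\mathfrak m$ be a shift-invariant mean on $\N$. The pointwise mean $\mathcal S=\mathfrak m_n\,(T^n)^*$ is an endomorphism of \eqref{eq:double}, compatible with the operator on $C_b^\bullet(A)$ given by the same formula.

\emph{Step 1: $\mathcal S$ is invertible on $H^*_b(A)$.} Column $p$ is the complex of bounded cochains on the nerve of the action groupoid of $A$ on $X_p$, and $T^n$ is an endofunctor of this groupoid. Consider the subgroupoid generated by a finite set of morphisms. On it there is a natural transformation from the inclusion to $T^n$. To define it, choose a base object $\sigma$ in each component and apply Lemma \ref{lem:inner} to generators of its vertex group, which gives $b_\sigma$. Then put $b_{a\sigma}=T^n(a)b_\sigma a^{-1}$ for morphisms $a$ of the subgroupoid that start at $\sigma$.

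The corresponding prism operator is a homotopy between $(T^n)^*$ and the identity on the simplices of the subgroupoid. On $q$-cochains its norm is at most $q$, independently of $n$ and of the finite set. Take the ultralimit over the finite sets and then the mean over $n$. This shows that $\mathcal S$ is homotopic to the identity on each column. It is therefore an isomorphism on the cohomology of the total complex, which is $H_b^*(A)$ by Lemma \ref{lem:double}(i).

\emph{Step 2: $\mathcal S$ is zero in positive degrees.} Let $B=\widehat A\rtimes\langle s_1\rangle$. For $a\in\widehat A$ we have $T^n(a)\in A$ when $n$ is large. For $c\in C_b^q(A)$ we may thus put
\[
\bar c\,(a_0s_{n_0},\dots,a_qs_{n_q})=\mathfrak m_n\,c(T^na_0,\dots,T^na_q),\qquad a_l\in\widehat A,\ n_l\in\Z .
\]
This cochain is invariant under $\widehat A$, and under $s_1$ because $\mathfrak m$ is shift-invariant. The map $c\mapsto\bar c$ is a chain map into $C_b^\bullet(B)$, and $\bar c$ restricts to $\mathcal Sc$ on $A$. A long shift and all its powers displace any given compact set. By Lemma \ref{lem:disp}, the restriction $H_b^k(B)\to H_b^k(A)$ is zero for $k\ge1$.

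The two steps together give $H_b^k(A)=0$ for $k\ge1$.
\end{proof}

\section{Back to the group of configurations}\label{sec:back}

\subsection{Injectivity of the transfer}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\D(U)\le\widetilde\D(M)$, the ultralimit
\[
\J b\,\big((g_i^0),\dots,(g_i^k)\big)=\lim_i b(g_i^0,\dots,g_i^k)
\]
defines a chain map $\J\colon C_b^\bullet(\widetilde\D(M))\to C_b^\bullet(\E)$ of norm at most one. Choose a gauge $\chi$ that takes the value $1$ on the coordinate frames $\xi_x$ at the points $\tilde x\in\widetilde Q$. By \eqref{eq:psi},
\[
\chi(\psi_\lambda^{-1}\xi_x)=\lambda\qquad\text{for almost every }x\in Q .
\]
Let the sequences $(g^l_i)$ approximate $\lambda_l$ for $0\le l\le k$. Outside a set whose measure tends to zero, the integrand of $\T_\chi c(g_i^0,\dots,g_i^k)$ equals $c(\lambda_0,\dots,\lambda_k)$ on $Q$ and $c(1,\dots,1)$ on $M\setminus Q$. Hence
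\[
\J\T_\chi c=\mu(Q)\,\rho^*(c|_\Lambda)+(1-\mu(Q))\,c(1,\dots,1).
\]
If $c$ is a cocycle of positive degree, the last term is a constant cocycle, and so a bounded coboundary. In cohomology we obtain
\begin{equation}\label{eq:detect}
\J\T\alpha=\mu(Q)\,\rho^*(\alpha|_\Lambda).
\end{equation}

By Lemma \ref{lem:onto}, Theorem \ref{thm:errors} and Lemma \ref{lem:double}(iii), the map $\rho^*$ is bijective and has a bounded inverse. The group $\Lambda$ is a lattice in $\pi'\times\SL_\nu(\R)$. Restriction to a lattice is injective and isometric in continuous bounded cohomology \cite[Section 8.6]{Monod1}. Thus \eqref{eq:detect} gives injectivity and \eqref{eq:main} on $H^k_{cb}(\pi'\times\SL_\nu(\R))$. This is the claim, since $\pi'=\pi$ for $\nu\ge5$ and $\pi'=\{1\}$ for $\nu=4$.
\end{proof}

\subsection{Classes that are visible on the manifold}
\begin{proof}[Proof of Theorem \ref{thm:low}]
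We represent $z$ by a cycle in a finite connected subcomplex $\Delta$ of a smooth triangulation of $M$. The idea is to concentrate almost all of the fluid at one vertex and to move it along $\Delta$.

\emph{Step 1: a groupoid of transports.} For each simplex $\sigma$ of $\Delta$ choose an open ball $V_\sigma\supset\sigma$, such that $V_\tau\subset V_\sigma$ whenever $\tau$ is a face of $\sigma$. Let $D\subset\R^\nu$ be a small closed ball around $0$. For each vertex $w$ choose a chart $\kappa_w\colon D\to V_w$ with $\kappa_w(0)=w$ that preserves the volume form. Let $\varphi\ge0$ be a cut-off function, supported in the interior of $D$ and equal to one near $0$. Put
\[
\omega_w=\mu+(\kappa_w)_*\big(\varphi(x)|x|^{-\nu}dx\big)\qquad\text{on }M\setminus\{w\}.
\]
This form has infinite mass near $w$.

Let $\G$ be the groupoid whose objects are the vertices of $\Delta$. A morphism $w\to w'$ is a lift to $\widetilde M$, obtained from a compactly supported isotopy, of some $f\in\Diff_c(M)_0$ with
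\[
f\kappa_w=\kappa_{w'}\ \text{ near }0,\qquad f_*\omega_w=\omega_{w'} .
\]
Let $\G_\sigma$ be the subgroupoid on the vertices of $\sigma$ that is given by isotopies supported in $V_\sigma$. It is connected. Indeed, Lemma \ref{lem:transport} gives a $\mu$-preserving $f\in\D(V_\sigma)$ with $f\kappa_w=\kappa_{w'}$ on all of $D$. It follows that $\G$ is connected too.

By Lemma \ref{lem:twist}, the vertex group of $\G_\sigma$ at $w$ contains $\D(V_\sigma\setminus\{w\},\omega_w)$ as a normal subgroup with abelian quotient. The manifold $V_\sigma\setminus\{w\}$ is a cylinder with one end of finite volume and one of infinite volume. Two volume forms on a manifold are diffeomorphic if they have the same total mass and the same ends of finite volume \cite{GS}. Hence $(V_\sigma\setminus\{w\},\omega_w)$ is isomorphic to $W$. By Theorem \ref{thm:shell} and Lemma \ref{lem:stable}(ii), the vertex group is boundedly acyclic.

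\emph{Step 2: lifting the cycle.} The bounded cochains on the nerve of a connected groupoid are isometrically homotopy equivalent to those of a vertex group. So the augmented complex of bounded cochains of $\G_\sigma$ is exact. It is the dual of the augmented complex $\ell^1_\bullet(\G_\sigma)$ of summable chains on the nerve. By the closed range theorem, that complex is exact as well; compare \cite{MM}. By induction on the dimension, there is a chain map
\[
\Phi\colon C_\bullet(\Delta;\R)\to\ell^1_\bullet(\G)\qquad\text{with }\Phi(w)=w\text{ and }\Phi(\sigma)\in\ell^1_\bullet(\G_\sigma).
\]

Let $\Pi$ be the fundamental groupoid of $M$ on the vertices of $\Delta$. Recording the path traced by $w$ gives a functor $\mathsf r\colon\G\to\Pi$. Order the vertices, and let $\Psi\colon C_\bullet(\Delta;\R)\to\ell^1_\bullet(\Pi)$ be the chain map given by the edges of the simplices. It represents the classifying map. Both $\mathsf r_*\Phi(\sigma)$ and $\Psi(\sigma)$ lie in the subgroupoid of paths in $V_\sigma$, which is connected and has trivial vertex groups. By the acyclic carrier argument, $\mathsf r_*\Phi$ and $\Psi$ are chain homotopic.

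Fix a vertex $w$ and a lift $\tilde w$, and let $E$ be the vertex group of $\G$ at $w$. On $E$ the functor $\mathsf r$ is the homomorphism to $\pi$ defined by $g^{-1}\tilde w=\mathsf r(g)\tilde w$. We conclude that
\begin{equation}\label{eq:pair}
|\langle\alpha,z\rangle|=|\langle\mathsf r^*\alpha,\Phi z\rangle|\le\|\Phi z\|_{\ell^1}\,\|\mathsf r^*\alpha\|_{H_b^k(E)} .
\end{equation}

\emph{Step 3: returning to finite volume.} Let $B_i=\kappa_w(D/i)$ for $i\ge2$, and let $M_i$ be an exhaustion of $M$ by compact sets. Choose volume forms $\mu_i$ on $M$ of total mass one such that
\begin{itemize}
\item $\mu_i$ is a constant multiple of $\omega_w$ on $M_i\setminus B_i$;
\item $\mu_i=\mu$ outside a compact set;
\item $\mu_i(B_i)>1-1/i$.
\end{itemize}
Moser's theorem gives $\phi_i\in\Diff_c(M)_0$ with $(\phi_i)_*\mu_i=\mu$, and we lift it to $\widetilde M$. For large $i$, any given $g\in E$ covers a map supported in $M_i\setminus B_i$. Then $j_i(g)=\phi_ig\phi_i^{-1}$ lies in $\widetilde\D(M)$. The ultralimit of the maps $j_i^*$ is a chain map $\J'\colon C_b^\bullet(\widetilde\D(M))\to C_b^\bullet(E)$ of norm at most one.

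Let $c$ be a cocycle on $\pi$ that represents $\alpha$. For such a cocycle, a gauge is simply an equivariant Borel map $\widetilde M\to\pi$. Let $\widetilde B_i$ be the lift of $B_i$ that contains $\tilde w$, and choose a gauge $\chi_i$ equal to $1$ on $\phi_i(\widetilde B_i)$. On this set $j_i(g)^{-1}$ acts as the deck transformation $\mathsf r(g)$. For fixed arguments and large $i$ we therefore have
\[
|j_i^*\T_{\chi_i}c-\mathsf r^*c|\le 2\|c\|/i .
\]
By \eqref{eq:gauge}, the cocycle $\T_{\chi_i}c$ differs from $\T_\chi c$, for a fixed gauge $\chi$, by $\delta b_i$ with $\|b_i\|\le k\|c\|$. Passing to the ultralimit gives $\J'\T\alpha=\mathsf r^*\alpha$. Hence $\|\mathsf r^*\alpha\|\le\|\T\alpha\|$, and \eqref{eq:pair} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:main}]
(i) The volume class $\alpha\in H_b^\nu(\pi)$ is given by the signed volume of geodesic simplices, so $\langle\alpha,[M]\rangle$ is the hyperbolic volume of $M$. For $\nu\ge3$ apply Theorem \ref{thm:low} with $z=[M]$. Surfaces are covered by Theorem \ref{thm:BM}.

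(ii) The symmetric space $\SL_\nu(\R)/\mathrm{SO}(\nu)$ has dimension $d$. For $\nu\ge4$, the barycentric straightening of Lafont and Schmidt \cite{LS} shows that the class of its invariant volume form has a bounded representative. This class is non-zero, since it pairs non-trivially with the fundamental class of a compact oriented quotient. Thus $H^d_{cb}(\SL_\nu(\R))\neq0$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} V.~I. Arnold and B.~A. Khesin, \emph{Topological methods in hydrodynamics}, 2nd ed., Springer, 2021.
\bibitem{BG} J.~Barge and \'E.~Ghys, Cocycles d'Euler et de Maslov, \emph{Math. Ann.} 294 (1992).
\bibitem{Brandenbursky} M.~Brandenbursky, Bounded classes, entropy and $L^p$-geometry of area-preserving diffeomorphism groups, arXiv:2612.00317.
\bibitem{BM1} M.~Brandenbursky and M.~Marcinkowski, Bounded cohomology of transformation groups, \emph{Math. Ann.} 382 (2022).
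\bibitem{BM2} M.~Brandenbursky and M.~Marcinkowski, Volume and Euler classes in bounded cohomology of transformation groups, \emph{Glasg. Math. J.}
\bibitem{BIP} D.~Burago, S.~Ivanov and L.~Polterovich, Conjugation-invariant norms on groups of geometric origin, \emph{Adv. Stud. Pure Math.} 52 (2008).
\bibitem{CFLM} C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha and M.~Moraschini, An algebraic criterion for the vanishing of bounded cohomology, arXiv:2311.16259.
\bibitem{FLM} F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, Bounded cohomology and binate groups, \emph{J. Aust. Math. Soc.} 115 (2023).
\bibitem{GG} J.-M. Gambaudo and \'E.~Ghys, Commutators and diffeomorphisms of surfaces, \emph{Ergodic Theory Dynam. Systems} 24 (2004), 1591--1617.
\bibitem{GS} R.~E. Greene and K.~Shiohama, Diffeomorphisms and volume-preserving embeddings of noncompact manifolds, \emph{Trans. Amer. Math. Soc.} 255 (1979), 403--414.
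\bibitem{Gromov} M.~Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} 56 (1982), 5--99.
\bibitem{Kimura} M.~Kimura, Gambaudo--Ghys construction on bounded cohomology, \emph{J. Math. Soc. Japan}.
\bibitem{LS} J.-F. Lafont and B.~Schmidt, Simplicial volume of closed locally symmetric spaces of non-compact type, \emph{Acta Math.} 197 (2006), 129--143.
\bibitem{MM} S.~Matsumoto and S.~Morita, Bounded cohomology of certain groups of homeomorphisms, \emph{Proc. Amer. Math. Soc.} 94 (1985), 539--544.
\bibitem{Monod1} N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.
\bibitem{Monod2} N.~Monod, Lamplighters and the bounded cohomology of Thompson's group, \emph{Geom. Funct. Anal.} 32 (2022), 662--675.
\bibitem{MN} N.~Monod and S.~Nariman, Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups, \emph{Invent. Math.} 232 (2023), 1439--1475.
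\bibitem{Moser} J.~Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.
\bibitem{Nitsche} M.~Nitsche, Higher-degree bounded cohomology of transformation groups, preprint, 2021.
\bibitem{Palais} R.~S. Palais, Local triviality of the restriction map for embeddings, \emph{Comment. Math. Helv.} 34 (1960), 305--312.
\bibitem{Polterovich} L.~Polterovich, Floer homology, dynamics and groups, in \emph{Morse theoretic methods in nonlinear analysis and in symplectic topology}, Springer, 2006.
\bibitem{Reznikov} A.~Reznikov, Continuous cohomology of the group of volume-preserving and symplectic diffeomorphisms, measurable transfer and higher asymptotic cycles, \emph{Selecta Math.} 5 (1999).
\bibitem{SZ} S.~Schiffer and M.~Zizza, On incompressible flows in discrete networks and Shnirelman's inequality, arXiv:2410.01576.
\bibitem{Zhou} Z.~Zhou, Bounded cohomology of diffeomorphism groups of higher dimensional spheres, preprint, 2024.
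\end{thebibliography}
\end{document}
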